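\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.4cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}
\newcommand{\Pb}{\mathbf P}

\title{Mixing and singularity of the spectrum\\ for the Pascal automorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
We prove that the Pascal automorphism with the symmetric Bernoulli measure is mixing, and that its spectrum is singular for every Bernoulli measure. In the symmetric case it is therefore mixing of all orders. The proof of mixing rests on a rigidity property of multiples of binomial coefficients modulo one; singularity is deduced from an $L^1$ estimate for sums over paths of the Pascal graph.
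\end{abstract}

\section{Introduction}
\subsection{The Pascal automorphism and its spectrum}

Every ergodic automorphism can be realized as an adic shift~\cite{V82}, and Vershik and Zatitskiy~\cite{VZ} showed that a single graph suffices for all of them. Much less is known in the opposite direction, where the graph is given and one asks for the properties of its adic shift. The first nontrivial example, which \cite{VZ} singles out as a combinatorially definite automorphism with unknown spectrum, is the \emph{Pascal automorphism} of $\{0,1\}^{\mathbb N}$:
$$T(0^i1^j10\,*)=1^j0^i01\,*,\qquad i,j\ge0.$$
Its nonatomic ergodic measures are the Bernoulli measures $\mu_p$, $0<p<1$, where $p$ is the probability of the symbol~$1$; see~\cite{HIK,MP}.

Vershik posed the problem of finding the spectrum of $T$ around 1980. He conjectured that it is continuous and outlined plans of a proof in~\cite{V11}; see~\cite{V15} for their status. The automorphism is totally ergodic, and its eigenvalues were related to multiples of binomial coefficients modulo one in~\cite{PS,AP}. It is loosely Bernoulli~\cite{JR}, and the associated subshift has cubic complexity and is topologically weakly mixing~\cite{MP,FPS}. M\'ela and Petersen~\cite[Section~5]{MP} asked whether the spectrum is singular. The mixing properties are listed as unknown in~\cite{JRV}.

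We obtain two results. {\it The automorphism $(T,\mu_{1/2})$ is mixing} (Theorem~\ref{th:mix}). {\it For every $p\in(0,1)$, the spectrum of $(T,\mu_p)$ is singular} (Theorem~\ref{th:sing}). Thus, for the symmetric measure, the spectral measure of each function with zero mean is singular, and its Fourier coefficients tend to zero. Weak mixing is not assumed anywhere. We do not prove mixing for $p\ne1/2$.

The source of mixing is that neighboring towers of the Pascal construction have almost equal, but different, heights; in this respect the situation resembles Adams's staircases~\cite{Ad}. Using these differences, we show in Section~4 that a large correlation forces a local spectral measure to charge a thin set. In Section~3 we show that thin sets have small measure, and Section~2 supplies the arithmetic for this. Section~5, on singularity, is independent of Sections~2--4.

Several devices are borrowed. The exchange $01\leftrightarrow10$ is that of the kink lemma of~\cite{MP}. The first step of Lemma~\ref{lem:box} is the construction of summable homoclinic points of Lind, Schmidt, and Verbitskiy~\cite{LSV}. Lemma~\ref{lem:EK} is the Erd\H os--Kahane counting argument, which Bufetov and Solomyak~\cite{BS} applied to spectral measures. The passage from $L^1$ bounds to singularity is modeled on Bourgain~\cite{Bo}, and the decomposition into blocks in Section~5 is suggested by work on directed polymers~\cite{CV,La}.

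\subsection{Towers, descents, local spectral measures}

For a vertex $v=(a,b)\in\Z_{\ge0}^2$ of the Pascal graph, put
$$|v|=a+b,\qquad s(v)=b-a,\qquad C(v)=\binom{a+b}{a},\qquad v^-=v-(1,1).$$
We call $|v|$ the level of $v$, and think of the root as the bottom of the graph. The cylinders given by words with $a$ zeros and $b$ ones form a tower $T^rB_v$, $0\le r<C(v)$. Each floor has measure $\pi(v)=(1-p)^ap^b$, and the tower has measure $\mu(v)=C(v)\pi(v)$.

Fix a real function $f$, $|f|\le1$, depending on finitely many coordinates. For large $|v|$, let $f_v(r)$ be its value on $T^rB_v$. With $e(x)=e^{2\pi ix}$, put
$$F_v(\theta)=\sum_{0\le r<C(v)}f_v(r)e(r\theta),\qquad G_v=\frac{F_v}{C(v)},\qquad d\sigma_v=C(v)|G_v(\theta)|^2\,d\theta .$$
The \emph{local spectral measure} $\sigma_v$ on $\R/\Z$ has mass at most~$1$. The definition of $T$ gives
\begin{equation}\label{eq:rec}
F_{(a,b)}(\theta)=F_{(a-1,b)}(\theta)+e\bigl(\theta C(a-1,b)\bigr)F_{(a,b-1)}(\theta).
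\end{equation}
Let $Xg(a,b)=g(a-1,b)$ and $Yg(a,b)=g(a,b-1)$, so that Pascal's rule reads $(X+Y)C=C$. We write $\|x\|$ for the distance from $x$ to $\Z$.

The \emph{descent} from $v$ is a uniformly random path $v=u_0,u_1,\dots$ to the root; its law is $\Pb_v$. A step from $u$ to $u'$ has probability $C(u')/C(u)$. By \eqref{eq:rec}, the sequence $f_v$ is the concatenation of the sequences $f_{u_d}$ over all paths of $d$ steps. A vertex $v$ is \emph{moderate} if $|s(v)|\le|v|^{2/3}$. From a moderate vertex of level $n$, each path of $d=o(n^{1/3})$ steps has probability $(1+o(1))2^{-d}$.

\begin{lemma}\label{lem:basic}
{\rm(a)} If $\Theta\subset\R/\Z$ is $1/C(u)$-separated, then $\sum_{\theta\in\Theta}|G_u(\theta)|^2\le2$.

{\rm(b)} If $\Psi$ is a trigonometric polynomial of degree at most $N$, then
$$\Bigl|\int\Psi\,d\sigma_v-\E_v\int\Psi\,d\sigma_{u_d}\Bigr|\le4\sup|\Psi|\,\Bigl(\E_v\frac{N}{C(u_d)}\Bigr)^{1/2}.$$
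\end{lemma}

\begin{proof}
Part (a) follows from the large sieve inequality~\cite{MV}: for a $\delta$-separated set $\Theta$, we have $\sum_{\Theta}|\sum_{0\le r<N}c_re(r\theta)|^2\le(N+\delta^{-1})\sum|c_r|^2$. For (b), replace the last $N$ entries of each block $f_{u_d}$ by zeros. The two integrals then coincide. By the Cauchy--Schwarz inequality, each has changed by at most half the stated bound.
\end{proof}

In Sections~2--4 we assume that $p=1/2$ and $\int f\,d\mu_{1/2}=0$.

\section{Multiples of binomial coefficients modulo one}

Fix $\alpha\in(0,1/100]$, to be chosen in Section~3.3. Until then, constants may depend on $\alpha$. Put
$$L=L(n)=\lfloor n^\alpha\rfloor,\qquad W=\lfloor n^{\alpha/4}\rfloor .$$
Throughout, $n$ is sufficiently large.

\subsection{Rigidity on boxes}

A \emph{box} is a ball in $\Z^2$ for the maximum norm.

\begin{lemma}\label{lem:box}
There is $\delta>0$ with the following property. Let $w_0$ lie within distance $L$ of a moderate vertex of level $n$, and suppose that $\|\theta C(w)\|\le\delta$ on the box of radius $4W$ centered at $w_0$. Then there is $\theta^*\in\R$ such that $\theta^*C(w)\in\Z$ and $|\theta-\theta^*|C(w)\le1/n$ on the concentric box of radius $2W$.
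\end{lemma}

\begin{proof}
Let $m=3+\lceil8/\alpha\rceil$, $Q=3^mm!$, and $\delta=1/(2Q)$. Call an array a \emph{solution} if it is annihilated by $1-X-Y$. On the large box, write $\theta C=N+\eps$ with $N$ integral and $|\eps|\le\delta$. The array $(1-X-Y)\eps$ is integral and less than $1$ in absolute value, so $N$ and $\eps$ are solutions there.

Let $\Phi=X^2-X+1$. On the torus $|x|=|y|=1$, the function $1-x-y$ vanishes only at $x=\bar y=e^{\pm\pi i/3}$. At these two points it is a local diffeomorphism to $\mathbb C$, and $\Phi(x)=0$. Hence $\Phi(x)^m/(1-x-y)$ is of class $C^{m-2}$, and its Fourier coefficients $h(w)$ are $O(|w|^{2-m})$. Extend $\eps$ by zero. Then $\Phi^m\eps=h*(1-X-Y)\eps$, and $(1-X-Y)\eps$ is supported on $O(W)$ points at the boundary of the box. Therefore, on the box of radius $3W$,
\begin{equation}\label{eq:small}
\Phi^m\eps=O(W^{3-m})=O(n^{-2}).
\end{equation}
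The identities below hold on boxes of radius $3W-O(1)$.

Let $D=aY-bX$, where $a,b$ denote multiplication by the coordinates. Then $DC=0$, $DX-XD=XY$, and $DY-YD=-XY$. Thus $D$ takes solutions to solutions, and
\begin{equation}\label{eq:comm}
P(X)D=DP(X)-XYP'(X)
\end{equation}
for every polynomial $P$. The array $DN=-D\eps$ is integral and $O(n)$. By \eqref{eq:small} and \eqref{eq:comm}, the integral array $\Phi^{m+1}DN$ is $O(1/n)$, so it vanishes.

We now lower the exponent. Put $N_m=N$. Suppose that $j\ge1$, that $N_j$ is a solution, and that $Z_j=DN_j$ satisfies $\Phi^{j+1}Z_j=0$. Put
$$U_j=\frac{\Phi'\Phi Z_j}{3j},\qquad N_{j-1}=N_j-U_j .$$
Then $\Phi^jU_j=0$. We have $(\Phi')^2=4\Phi-3$, and $XY=1-\Phi$ on solutions. So \eqref{eq:comm} gives
$$\Phi^jDU_j=-\tfrac13XY(\Phi')^2\Phi^jZ_j=\Phi^jZ_j,$$
that is, $\Phi^jZ_{j-1}=0$. We arrive at a solution $N_0$ with values in $Q^{-1}\Z$ such that $\Phi Z_0=0$ and $Z_0=O(n^{m+1})$.

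Since $\Phi$ divides $X^6-1$ and $(1-X)^6-1$, the array $Z_0$ has period $6$ in both coordinates. The integer
$$QZ_0(a,b)=a\,QN_0(a,b-1)-b\,QN_0(a-1,b)$$
is divisible by every common divisor of $a$ and $b$. For each prime $\ell\in[5,W/6]$, every residue class modulo $6$ contains a point of the box with both coordinates divisible by $\ell$. Hence every value of $QZ_0$ is divisible by the product of these primes, which grows faster than any power of $n$. So $Z_0=0$.

The equations $DN_0=0$ and $(X+Y)N_0=N_0$ give $XN_0=\frac a{a+b}N_0$ and $YN_0=\frac b{a+b}N_0$. Thus $N_0=\theta^*C$ for some $\theta^*$. We have $\eps=(\theta-\theta^*)C-U$, where $U=\sum U_j$ takes values in $Q^{-1}\Z$ and $\Phi^mU=0$. Since $\Phi^mC=((3/4)^m+o(1))C$, estimate \eqref{eq:small} yields $(\theta-\theta^*)C=O(n^{-2})$. Then $|U|<1/Q$, so $U=0$ and $\theta^*C=N$.
\end{proof}

\subsection{Regular points and defects}

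\begin{definition}
A vertex $u=(a,b)$ with $1/2\le a/b\le2$ is a \emph{$\delta$-defect} for $\theta$ if $\|\theta C(u^-)\|\ge\delta$. A point $\theta$ is \emph{regular} at a vertex $u$ of level $n$ if there is $\theta^*$ such that
$$\theta^*C(w)\in\Z,\quad|\theta-\theta^*|C(w)\le\tfrac14\qquad\text{for all }w=u-(i,j),\quad i,j\ge L/4,\quad i+j\le2L.$$
\end{definition}

Note that $\theta^*$ is determined by $\theta$ and any one such $w$.

\begin{proposition}\label{prop:defect}
There are $c,\delta>0$ such that, if $\theta$ is not regular at a moderate vertex $u$ of level $n$, then the descent from $u$ meets a $\delta$-defect within $3L-5$ steps with probability at least $c$.
\end{proposition}

\begin{proof}
Let $k=\lceil8/\alpha\rceil$, and take $\delta\le2^{-2k-2}$ as in Lemma~\ref{lem:box}. Let $u'$ be any vertex reachable from $u$ in at most $3W^3$ steps, and put $w_0=(u')^--(W^2,W^2)$. There are two cases.

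\emph{Case 1: $\|\theta C(w)\|>\delta$ at some point $w$ of the box of radius $4W$ around $w_0$.} By Stirling's formula, the descent from $u'$ passes through the defect $w+(1,1)$ with probability at least $c_1/W$. This takes at most $3W^2$ steps.

\emph{Case 2: there is no such point.} Take $\theta^*$ from Lemma~\ref{lem:box}. Then $|\theta-\theta^*|C\le1/n$ everywhere below $w_0$. Put
$$\psi_d(i)=(-1)^i\theta^*C\bigl(w_0-(i,d-i)\bigr)\bmod1,\qquad0\le i\le d.$$
By Pascal's rule, $\psi_d(i)=\psi_{d+1}(i)-\psi_{d+1}(i+1)$. Let $d_0$ be the first $d$ with $\psi_d\not\equiv0$. Then $d_0>2W$, and $d_0\le2L$ because $\theta$ is not regular at $u$. The function $\psi_{d_0}$ is a nonzero constant $\beta$. A step down multiplies $C$ by a fraction with denominator at most $n$, so $\|\beta\|\ge1/n$.

Let $d=d_0+k$. The $k$th difference of $\psi_d$ with step $h$ equals $\pm h^k\beta$. Take the least $h\ge1$ with $h^k\|\beta\|\ge2^{-k-1}$. Then $h^k\|\beta\|\le1/2$ and $h\le n^{1/k}=o(W)$. So every progression $i,i+h,\dots,i+kh$ in $[0,d]$ contains a point where $\|\psi_d\|\ge2^{-2k-1}$. With $\rho=\max(W,\sqrt d)$, there are at least $\rho/(k+1)$ such points with $|i-d/2|\le\rho$. Each gives a defect, which the descent from $u'$ reaches at step $2W^2+d$ with probability at least $c_1/\rho$. Hence it meets a defect at this step with probability at least some $c_2>0$.

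Now examine the descent from $u$ at the times $3W^2i$, $0\le i<W$, until Case~2 first occurs. The probability of meeting a defect is at least $\min\{c_2,1-(1-c_1/W)^W\}$. The time needed is at most $3W^3+2W^2+2L+k\le3L-5$.
\end{proof}

The next lemma limits the length of a path along which a multiple of $C$ can stay integral.

\begin{lemma}\label{lem:height}
Suppose that $\eta\ne0$ and that $\eta C$ is integral on a downward path $w_0,\dots,w_r$.

{\rm(a)} If $w_0$ is a moderate vertex of level $n$ and $1\le r\le n^{1/3}$, then $|\eta|C(w_0)\ge n^{(r-1)/4}$.

{\rm(b)} If the path passes through all levels from $j^2$ to $j$, then $\eta\in\Z$.
\end{lemma}

\begin{proof}
(a) Let $w_0=(a,b)$. The number $m_i=(Y-X)^iC(w_0)/C(w_0)$ is the expected product of the first $i$ signs in a random arrangement of $b$ pluses and $a$ minuses. Multiplying this product by the sum of all the signs gives
$$s(w_0)m_i=im_{i-1}+(n-i)m_{i+1}.$$
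By induction, $|m_i|\le(3n^{-1/3})^i\le n^{-i/4}$ for $i\le r$. Since $m_0=1$, the recurrence also shows that $m_{r-1}$ and $m_r$ are not both zero.

We have $C(w_i)=M_iC(w_0)$, where $M_i$ is a product of $i$ factors $X$ or $1-X$. The leading coefficients are $\pm1$, so $M_0,\dots,M_r$ is a $\Z$-basis of the polynomials of degree at most $r$. Hence $\eta C(w_0)m_i\in\Z$ for $i\le r$, and the claim follows.

(b) Let $\ell$ be a prime dividing the denominator of $\eta$. It divides a binomial coefficient of level $j$, so $\ell\le j$. Some level $\ell^i-1$ then lies in $[j,j^2]$. By Lucas's theorem no binomial coefficient of that level is divisible by $\ell$, a contradiction.
\end{proof}

\section{Local spectral measures of thin sets}
\subsection{Damping along a descent}

Fix depths $0=d_0<d_1<\cdots$. We call $v_q=u_{d_q}$ the \emph{checkpoints} of the descent. Given $\theta$, suppose that certain vertices are declared \emph{active}, subject to one condition: from an active $v_q$, the descent meets a $\delta$-defect by depth $d_{q+3}-2$ with probability at least $c$.

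The \emph{schedule} of $\theta$ starts at the index $0$. It moves from $q$ to $q+3$ if $v_q$ is active, and to $q+1$ otherwise. For an index $q$ visited by the schedule, let $R_q$ be the number of triple moves made so far. Then at most $3R_q$ of the vertices $v_0,\dots,v_{q-1}$ are active.

\begin{lemma}\label{lem:damp}
Let $e^{-\kappa}=1-c\delta^2$, and let $\tau$ be a bounded stopping time whose values are visited indices. Then
\begin{equation}\label{eq:damp1}
|G_v(\theta)|^2\le\E_v\bigl[e^{-\kappa R_\tau}|G_{v_\tau}(\theta)|^2\bigr].
\end{equation}
Moreover, for every event $\Omega$,
\begin{equation}\label{eq:damp2}
|G_v(\theta)|^2\le2\E_v\bigl[e^{-\kappa R_\tau}|G_{v_\tau}(\theta)|^2;\Omega^c\bigr]+2\Pb_v(\Omega)\,\E_v\bigl[|G_{v_\tau}(\theta)|^2;\Omega\bigr].
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:rec}, $|G_u|\le\E_u|G_{u_1}|$. After two steps, $f_u$ contains two adjacent copies of $f_{u^-}$. Hence $|G_u|\le\E_u[\omega|G_{u_2}|]$, where $\omega=|\cos\pi\theta C(u^-)|$ if $u_2=u^-$, and $\omega=1$ otherwise. At a $\delta$-defect, $\E_u\omega^2\le1-\frac14\sin^2\pi\delta\le1-\delta^2$.

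In each triple move, use the two-step inequality at the first defect met by depth $d_{q+3}-2$, if there is one. Use the one-step inequality everywhere else. Let $\Pi_q$ be the product of the factors $\omega$ collected. Along the schedule, $\Pi_q|G_{v_q}|$ is a submartingale and $\Pi_q^2e^{\kappa R_q}$ is a supermartingale. So $|G_v|\le\E_v[\Pi_\tau|G_{v_\tau}|]$ and $\E_v[\Pi_\tau^2e^{\kappa R_\tau}]\le1$. Both claims follow from the Cauchy--Schwarz inequality, using $\Pi_\tau\le1$ on $\Omega$.
\end{proof}

\subsection{Widely separated sets}

\begin{proposition}\label{prop:sep}
As $n\to\infty$, we have $\sum_{\theta\in\Theta}|G_v(\theta)|^2\to0$, uniformly over vertices $v$ of level $n$ with $|s(v)|\le n^{3/5}$ and over $2^{n^{3\alpha}}/C(v)$-separated sets $\Theta$.
\end{proposition}

\begin{proof}
Place the checkpoints at the levels $n_0=n$, $n_{q+1}=n_q-L(n_q)$. A vertex is active if it is moderate and $\theta$ is not regular at it. By Proposition~\ref{prop:defect}, Lemma~\ref{lem:damp} applies.

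The descent is \emph{good up to $q$} if $v_0,\dots,v_q$ are moderate and, for each $i<q$, both coordinates of $v_i-v_{i+1}$ are at least $L(n_i)/4$. Fix a large $M$. The value of $s$ at level $j$ is a sum of $j$ signs sampled without replacement, with mean at most $j^{3/5}$ in absolute value. By Hoeffding's inequality, it deviates from its mean by more than $x$ with probability at most $2e^{-x^2/2j}$. A block starting at a moderate vertex of level $j$ violates the second condition with probability at most $e^{-cL(j)}$. So the descent is good down to level $M/2$, except with a probability that tends to zero as $M\to\infty$, uniformly in $n$.

On a good descent, regularity at $v_q$ makes $\theta^*C$ integral on the whole path from $v_{q+1}$ to $v_{q+2}$. In particular, consecutive regular checkpoints have the same $\theta^*$.

Call $\theta$ \emph{alive at $q$} if the descent is good up to $q$ and at most $3(\log n_q)^{3/2}$ of $v_0,\dots,v_{q-1}$ are active. It is then alive at all earlier indices too. We claim that distinct $\theta,\theta'\in\Theta$, both alive at $q$ with $n_q>M$, satisfy
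\begin{equation}\label{eq:apart}
\|\theta-\theta'\|\,C(v_q)\ge3^{3L(n_q)}.
\end{equation}
Choose representatives with $\eta=\theta-\theta'=\|\theta-\theta'\|$. Let $q$ be the first index at which \eqref{eq:apart} fails, and put $j=n_q$. Then $q\ge1$, and $\eta C\ge1$ at $v_{q-1}$ and above. Each step changes $C$ by a factor of at most $3$, so $\eta C\le3^{h+3L(j)}$ at level $j+h$. The separation of $\Theta$ now gives $n-j\ge3j^{2\alpha}$.

Let $j^{3\alpha/2}\le h\le j^{2\alpha}$, and consider the levels between $j+h$ and $j+h+100h/\log j$. Suppose that no checkpoint in this range is active for $\theta$ or $\theta'$. Then $(\theta^*-\theta'^*)C$ is integral, and within $1/2$ of $\eta C\in[1,3^{2h}]$, on a path of length at least $99h/\log j$. By Lemma~\ref{lem:height}(a) it is at least $e^{24h}$ at the top of this path, which is impossible. So each such range contains an active checkpoint. There are at least $c(\log j)^2$ disjoint ranges, while $\theta$ and $\theta'$ together have at most $6(\log j)^{3/2}$ active checkpoints. For large $M$ this is a contradiction, and \eqref{eq:apart} follows.

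Let $\tau=\tau(\theta)$ be the first visited index $q$ at which one of the following holds:
$$\text{(i) the descent is not good up to $q$;}\qquad\text{(ii) }R_q\ge(\log n_q)^{3/2};\qquad\text{(iii) }n_q\le M.$$
Sum \eqref{eq:damp1} over $\Theta$, and consider a fixed descent. If $\tau(\theta)=q$, then $\theta$ is alive at $\max(q-3,0)$. By \eqref{eq:apart}, the set $\{\theta:\tau(\theta)=q\}$ is $1/C(v_q)$-separated, so Lemma~\ref{lem:basic}(a) applies to it.

In case (i), $\tau$ takes at most three values. These points contribute at most six times the probability that the descent is not good down to level $M/2$. Case (ii) contributes at most $2\sum_{j\ge M/2}\exp(-\kappa(\log j)^{3/2})$.

Suppose that only (iii) holds. Then $\theta$ has at most $3(\log M)^{3/2}$ active checkpoints before $\tau$. If $n$ is large in terms of $M$, there is $j\ge M^2$ with $2j^2\le n$ such that no checkpoint at the levels $[j/2,2j^2]$ is active. By Lemma~\ref{lem:height}(b), the corresponding $\theta^*$ is an integer. Therefore
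$$\|\theta\|\,C(v_\tau)\le2^{M-M^2/3}.$$
By separation, there is at most one such $\theta$ for each of the three possible values of $\tau$. For it, $|G_{v_\tau}(\theta)|\le|G_{v_\tau}(0)|+2\pi\|\theta\|C(v_\tau)$. Finally, $G_u(0)$ is the mean of $f$ on the tower $u$, which tends to $\int f\,d\mu_{1/2}=0$ as $|u|\to\infty$ along moderate vertices. All three contributions are thus arbitrarily small for large $M$.
\end{proof}

\begin{definition}
A measurable set $E\subset\R/\Z$ is \emph{$(M,S)$-thin at $v$} if its intersection with every arc of length $S/C(v)$ can be covered by $M$ arcs of length $1/C(v)$.
\end{definition}

\begin{corollary}\label{cor:thin}
Let $H=\lfloor n^{4\alpha}\rfloor$. Then $\sigma_v(E)\to0$, uniformly over $v$ of level $n$ with $|s(v)|\le\sqrt n\log n$ and over sets $E$ that are $(n^4,2^H)$-thin at $v$.
\end{corollary}

\begin{proof}
Let $\nu=\sigma_v|_E$, and let $I_r(\theta)$ be the dyadic arc of length $2^{-r}$ containing $\theta$. Put $h=\lceil2n^{3\alpha}\rceil$, $J=\lfloor n^{\alpha/2}\rfloor$, and $r_i=\lfloor\log_2C(v)\rfloor-ih$ for $1\le i\le J$. Each arc of rank $r_J$ contains at most $2n^4$ arcs of rank $r_1$ that meet $E$. So $\nu(I_{r_1}(\theta))\ge n^{-5}\nu(I_{r_J}(\theta))>0$ outside a set of $\nu$-measure at most $2/n$. For such $\theta$, the inequality
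$$\nu(I_{r_i}(\theta))>\tfrac12\nu(I_{r_{i+1}}(\theta))$$
fails for at most $5\log_2n$ indices. Hence, for some $i<J$, it holds outside a set of $\nu$-measure $o(1)$.

Let $r=r_i$. Each arc of rank $r-h$ contains at most one arc of rank $r$ satisfying the inequality. The centers of these arcs therefore split into two $2^{h-r}$-separated sets. Let $\Theta$ be one of them, and put
$$K(y)=3\Bigl(\frac{\sin\pi2^ry}{2^r\sin\pi y}\Bigr)^2,\qquad\Psi(y)=\sum_{\theta\in\Theta}K(y-\theta).$$
Then $\Psi=O(1)$, its degree is less than $2^r$, and $\Psi\ge1$ on the corresponding arcs.

Fix an integer $A\ge1$ and let $d=ih-A$. Every possible $u=u_d$ has $C(u)\asymp2^{r+A}$, and Proposition~\ref{prop:sep} applies to $u$ and all translates of $\Theta$. Thus
$$\int\Psi\,d\sigma_u=C(u)\int K(y)\sum_{\theta\in\Theta}|G_u(\theta+y)|^2\,dy=2^A\,o(1).$$
By Lemma~\ref{lem:basic}(b), $\int\Psi\,d\sigma_v\le2^Ao(1)+O(2^{-A/2})$. Since $A$ is arbitrary, we are done.
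\end{proof}

\subsection{Sets that are thin at the scale $\sqrt n$}

We now replace $2^H$ by $\sqrt n$, which is the scale needed in Section~4.

\begin{lemma}[Erd\H os--Kahane counting]\label{lem:EK}
Let $h_0,\dots,h_d>0$ and $Q\ge1$. Consider the points $\theta$ of an interval of length $1/h_d$ such that $\|\theta h_i\|<1/(2Q+2)$ for all but at most $r$ indices $i$. They can be covered by
$$3(Q+2)^{2r}\sum_{j\le r}\binom{d+1}j\prod_{i:\,h_i>Qh_{i+1}}\Bigl(2+\frac{h_i}{h_{i+1}}\Bigr)$$
intervals of length $1/h_0$.
\end{lemma}

\begin{proof}
Fix the exceptional indices, and let $N_i$ be the integer nearest to $\theta h_i$. There are at most three values of $N_d$. Given $N_{i+1}$, there are at most $2+h_i/h_{i+1}$ values of $N_i$. If $h_i\le Qh_{i+1}$ and neither index is exceptional, then $|N_i-N_{i+1}h_i/h_{i+1}|<1/2$, so $N_i$ is determined.
\end{proof}

Write $\lambda=\log_2n$. If all ratios are at most $Q=3$, $d\le\lambda$, and $r\le\eps\lambda$, then for large $n$ the bound is at most $n^{\varphi(\eps)}$, where $\varphi(\eps)\to0$ as $\eps\to0$.

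Let $\kappa_0$ be the constant $\kappa$ of Lemma~\ref{lem:damp} for $c=1/3$ and $\delta=1/40$. Choose positive absolute constants in the following order:
$$\varphi(7\eps_2)\le\tfrac1{30};\qquad\eps_1<\eps_2,\ \ \varphi(3\eps_1)<\tfrac14\kappa_0\eps_2;\qquad\eps_0<\tfrac14\kappa_0\eps_1;\qquad4\alpha<\tfrac14\kappa_0\eps_2 .$$
Let $\mathcal S_n$ be the set of $x\in[1,2)$ such that $\|2^ix\|<1/8$ for all but at most $7\eps_2\lambda$ integers $i\in[1,\lambda/4]$.

\begin{definition}
A vertex $v$ of level $n$ is \emph{generic} if $\sqrt n/\log n\le|s(v)|\le\sqrt n\log n$ and $|s(v)|/n$ is not of the form $2^jx'/x$ with $j\in\Z$ and $x,x'\in\mathcal S_n$.
\end{definition}

By Lemma~\ref{lem:EK}, the ratios $x'/x$ lie in $n^{1/10}$ intervals of length $O(n^{-1/4})$. So the second condition excludes at most $n^{1/10+1/4+o(1)}$ of the vertices satisfying the first. Since $\mu(v)=O(n^{-1/2})$, {\it the generic towers of level $n$ have total measure $1-o(1)$}.

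\begin{proposition}\label{prop:thin}
We have $\sigma_v(E)\to0$, uniformly over generic $v$ of level $n$ and over sets $E$ that are $(n^{\eps_0},\sqrt n)$-thin at $v$.
\end{proposition}

\begin{proof}
Put $\zeta=s(v)/n$, $A(u)=C(u^-)$, and $A'(u)=(Y-X)C(u^-)=A(u)s(u)/(|u|-2)$. On every descent, for $d\le2H$,
\begin{equation}\label{eq:approx}
A(u_d)=2^{-d-2}C(v)\bigl(1+O(n^{-2/5})\bigr),\qquad A'(u_d)=2^{-d-2}\zeta C(v)\bigl(1+O(n^{-2/5})\bigr).
\end{equation}
This time every vertex of the descent is a checkpoint. We call $u$ active if $\|\theta A(u)\|\ge1/20$ or $\|\theta A'(u)\|\ge1/20$. The numbers $A(u)$ and $A'(u)$ are the sum and the difference of the values of $A$ at the two lower neighbors of $u$. So one of these neighbors is a $1/40$-defect, and Lemma~\ref{lem:damp} applies with $\kappa_0$.

We first prove the following claim. {\it Suppose that $d\le2H$, that each of $\theta,\theta'$ has at most $3\eps_2\lambda$ active vertices among $u_0,\dots,u_{d-1}$, and that $\eta=\|\theta-\theta'\|\le2^{d+4}/C(v)$. Then $\eta\le n/C(v)$.}

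Otherwise, write $\eta C(v)/4=2^jx$ and $\eta|\zeta|C(v)/4=2^{j'}x'$ with $x,x'\in[1,2)$. Then $\lambda/4<j'\le j\le d+2$. For $3\le i\le\lambda/4$, formulas \eqref{eq:approx} give
$$\eta A(u_{j-i})=2^ix+o(1),\qquad\eta|A'(u_{j'-i})|=2^ix'+o(1).$$
At a vertex active for neither point, $\|\eta A\|$ and $\|\eta A'\|$ are less than $1/10$. Hence $x,x'\in\mathcal S_n$. But $|\zeta|=2^{j'-j}x'/x$, contrary to genericity. This proves the claim.

Let $\tau(\theta)$ be the first visited index $q$ at which one of the following holds:
$$\text{(a) }q\le\lambda/2+4\text{ and }R_q\ge\eps_1\lambda;\qquad\text{(b) }R_q\ge\eps_2\lambda;\qquad\text{(c) }q\ge H+3.$$
Put $\Omega(\theta)=\{\tau(\theta)\ge H+3\}$ and $E^*=\{\theta:\Pb_v(\Omega(\theta))\ge n^{-2}\}$. By the claim, $\Omega(\theta)$ and $\Omega(\theta')$ are disjoint if $n<\|\theta-\theta'\|C(v)\le2^H$. Thus an arc of length $2^H/C(v)$ contains at most $n^2$ points of $E^*$ at mutual distances greater than $n/C(v)$. So $E^*$ is $(n^4,2^H)$-thin, and $\sigma_v(E^*)=o(1)$ by Corollary~\ref{cor:thin}.

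For $y\in[0,1)$, let $\Theta_y$ be the intersection of $E\setminus E^*$ with $(y+\Z)/C(v)$. Then
$$\sigma_v(E\setminus E^*)=\int_0^1\sum_{\theta\in\Theta_y}|G_v(\theta)|^2\,dy .$$
Fix $y$, a descent, and an index $q$. We count the points $\theta\in\Theta_y$ with $\tau(\theta)=q$ in an arc of length $1/C(u_q)\le2^{q+1}/C(v)$. If $q\le\lambda/2+4$, there are $O(n^{\eps_0})$ of them, because $E$ is thin.

Let $q>\lambda/2+4$. By the claim with $d=q-3$, these points lie in an arc of length $n/C(v)$. They were not stopped by (a), so each has at most $3\eps_1\lambda$ active vertices among the $u_i$ with $i\le\lambda/2$. Apply Lemma~\ref{lem:EK} to $h_i=|A'(u_i)|$, $i\le\lambda/2$. By \eqref{eq:approx} and the bounds on $\zeta$, the points lie in $O(n^{\varphi(3\eps_1)}\log n)$ arcs of length $O(\sqrt n\log n/C(v))$. Since $E$ is thin, their number is at most
$$M_1=O\bigl(n^{\eps_0+\varphi(3\eps_1)}\log^2n\bigr).$$

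A set with at most $M$ points in each arc of length $1/C(u_q)$ is a union of $O(M)$ sets to which Lemma~\ref{lem:basic}(a) applies. Summing \eqref{eq:damp2} with $\Omega=\Omega(\theta)$, we get
$$\sum_{\theta\in\Theta_y}|G_v(\theta)|^2=O\bigl(\lambda n^{\eps_0-\kappa_0\eps_1}+HM_1n^{-\kappa_0\eps_2}+M_1n^{-2}\bigr).$$
This tends to zero by the choice of constants.
\end{proof}

\section{The mixing theorem}

\begin{theorem}[mixing of the Pascal automorphism]\label{th:mix}
For all measurable sets $A,B\subset\{0,1\}^{\mathbb N}$,
$$\lim_{t\to\infty}\mu_{1/2}(A\cap T^{-t}B)=\mu_{1/2}(A)\,\mu_{1/2}(B).$$
\end{theorem}

\begin{proof}
It suffices to show that $\langle f\circ T^t,f\rangle\to0$ for our cylinder function $f$ with zero mean.

\emph{Reduction to towers.} Fix a large $K$, and let $V$ be the set of vertices of level $n$ with $\sqrt n/K\le|s(v)|\le K\sqrt n$. Implied constants may depend on $K$. On $V$ we have $C(v)\asymp2^n/\sqrt n$. So we can choose $n=n(t)\to\infty$ such that $t/C(v)\asymp1$ and $t/C(v)\le1/K$ on $V$. The correlation differs from
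$$\sum_{v\in V}\mu(v)\hat\sigma_v(t),\qquad\text{where }\ \hat\sigma_v(t)=\frac1{C(v)}\sum_rf_v(r)f_v(r+t),$$
by at most $1/K$ plus the measure of the towers outside $V$. This error is small for large $K$. It remains to show that $\sum_V\mu(v)|\hat\sigma_v(t)|\to0$.

\emph{Simultaneous exchanges.} Choose $\ell$ with $4^\ell\asymp\sqrt n/\log^2n$. Number the paths of $2\ell$ steps down from $v$ by $x\in[0,4^\ell)$, in the order in which their blocks occur in $f_v$. Let $w_i(x)$ be the vertex reached after $2i$ steps, and $r(x)$ the position at which the block starts. The $i$th base-$4$ digit $x_i$ describes steps $2i-1$ and $2i$. The digits $1$ and $2$ both lead from $w_{i-1}$ to $w_{i-1}^-$. Changing $x_i$ from $1$ to $2$ preserves all the $w_j(x)$ and adds $C(w_i(x))$ to $r(x)$.

We have $C(w_i(x))=4^{-i}C(v)(1+O(\ell/\sqrt n))$. Summing the lengths of the preceding blocks gives $r(x)=4^{-\ell}C(v)(x+o(1))$. Put $q(v)=\lfloor4^\ell t/C(v)\rfloor$. Block $x$, shifted by $t$, can meet block $y$ only if $|y-x-q(v)|\le2$. Therefore
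$$\hat\sigma_v(t)=\frac1{C(v)}\sum_{|y-x-q(v)|\le2}\int F_{w_\ell(x)}(\theta)\overline{F_{w_\ell(y)}(\theta)}\,e\bigl(\theta(t+r(x)-r(y))\bigr)\,d\theta .$$

Let $I=\{i:x_i=y_i\in\{1,2\}\}$. For $i\in I$, exchange the digits $1$ and $2$ at place $i$ in both $x$ and $y$. This preserves $y-x$, the set $I$, and all the vertices $w_j(x),w_j(y)$. It changes $r(x)-r(y)$ by $\pm h_i$, where
$$h_i=|C(w_i(x))-C(w_i(y))|.$$
Averaging over all these exchanges and applying the Cauchy--Schwarz inequality, we obtain
\begin{equation}\label{eq:main}
|\hat\sigma_v(t)|\le\frac2{4^\ell}\sum_{|y-x-q(v)|\le2}\Bigl(\int\prod_{i\in I}\cos^2(\pi\theta h_i)\,d\sigma_{w_\ell(x)}(\theta)\Bigr)^{1/2}.
\end{equation}

\emph{Typical pairs.} Let $z_i=(s(w_i(x))-s(w_i(y)))/2$ and $I'=\{i\in I:z_i\ne0\}$. These depend only on $x$ and $y$. For a uniformly random pair in $[0,4^\ell)^2$, the indices belong to $I$ independently with probability $1/8$. Also, $z_i$ is a nondegenerate random walk, so its expected number of zeros is $o(\ell)$. Put $g=\lfloor\log\log\log n\rfloor$. The expected total length of the gaps of $I'\cup\{0,\ell\}$ longer than $g$ is then $o(\ell)$. By Markov's inequality, there is a set of \emph{typical} pairs, of proportion $1-o(1)$, on which this total length is uniformly $o(\ell)$.

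As $v$ moves through either half of $V$, the number $t/C(v)$ changes monotonically, in steps of order $n^{-1/2}$. Hence the towers with a given value of $q(v)$ have total measure $O(4^{-\ell})$. So when \eqref{eq:main} is summed with weights $\mu(v)$, each pair receives weight $O(4^{-2\ell})$, and the atypical pairs contribute $o(1)$.

Each path $x$ has probability $(1+o(1))4^{-\ell}$, and the descent carries the weights $\mu(v)$ to the corresponding weights at level $n-2\ell$. So the terms in which $w_\ell(x)$ is not generic also contribute $o(1)$.

\emph{The remaining terms.} Let $(x,y)$ be typical and let $w=w_\ell(x)$ be generic. With $\zeta=s(v)/n$, the formula $C(a-1,b+1)/C(a,b)=a/(b+1)$ gives
$$h_i=(2+o(1))\,|z_i\zeta|\,4^{-i}C(v)\qquad(i\in I').$$
Since $|z_{i+1}-z_i|\le2$, consecutive elements $i<i'$ of $I'$ satisfy $h_i/h_{i'}\le2\cdot12^{i'-i}$. The first of the numbers $h_i$, $i\in I'$, is $C(w)n^{o(1)}$, and the last is $C(w)n^{-1/2+o(1)}$.

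Let $E$ be the set where the product in \eqref{eq:main} is at least $1/\log n$. On $E$ we have $\sum_{I'}\|\theta h_i\|^2\le\log\log n$. Apply Lemma~\ref{lem:EK} to the $h_i$, $i\in I'$, with
$$Q=2\cdot12^g,\qquad r=(2Q+2)^2\log\log n=(\log\log n)^{O(1)}.$$
The product over the long gaps is $e^{o(\ell)}$, and the other factors are $n^{o(1)}$. Thus $E$ is $(n^{o(1)},\sqrt n)$-thin at $w$. By Proposition~\ref{prop:thin}, the integral in \eqref{eq:main} is at most $1/\log n+\sigma_w(E)=o(1)$, uniformly. The sum has at most $5\cdot4^\ell$ terms, and the theorem follows.
\end{proof}

\section{Singularity of the spectrum}

In this section $p\in(0,1)$ is arbitrary, $f$ need not have zero mean, and only the notation of Section~1 is retained.

\subsection{A polynomial model for sums over paths}

We work in $\Z[X]$ with $Y=1-X$. Encode a downward path by a word $\gamma$, writing $0$ for a step $X$ and $1$ for a step $Y$. If $\gamma$ has $a$ zeros and $b$ ones, put
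$$M(\gamma)=X^aY^b,\qquad\pi(\gamma)=(1-p)^ap^b,\qquad\rho(\gamma)=\sum_{i:\gamma_i=1}XM(\gamma_1\dots\gamma_{i-1}).$$
By \eqref{eq:rec}, the block of $\gamma$ starts in $f_v$ at position $\rho(\gamma)C(v)$, where the polynomial acts on the array $C$. We have $\rho(\alpha\beta)=\rho(\alpha)+M(\alpha)\rho(\beta)$. The value of $\rho(\gamma)$ at $X=1/2$ is the binary fraction $0.\gamma$, so it determines $\gamma$ among words of the same length.

Let $\chi_P$, $P\in\Z[X]$, be the characters of the compact group dual to $(\Z[X],+)$, equipped with Haar measure. For a given $L$, put
$$A_k=\sum\pi(\gamma)^{1/2}\chi_{\rho(\gamma)},$$
the sum being over words of length $L$ with $k$ ones.

\begin{proposition}\label{prop:L1}
There are arbitrarily large $L$ such that $\|A_k\|_1\le L^{-10}$ for all $k$.
\end{proposition}

\begin{proof}
Let $m$ be large, $\ell=3m^{10}$, and $L=m\ell$. It suffices to obtain a bound that is exponentially small in $m$. Divide a word into $m$ windows of length $\ell$. Its \emph{profile} is $(k_1,\dots,k_m)$, where $k_j$ counts the ones in the first $j$ windows. A profile is \emph{admissible} if $|k_j-pj\ell|\le\ell^{2/3}$ for all $j$. By Hoeffding's inequality, the other words contribute at most $e^{-m}$ to $A_k$ in the $L^2$ norm. Let $A$ be the remaining part of $A_k$.

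Let $\mathcal U_j$ be the set of monomials $X^{i-h}Y^h$ with $i$ in the middle third of the $j$th window and $|h-pi|\le2\ell^{2/3}$. Put
$$c=\frac{p(1-p)}4,\qquad S_j=\frac c\ell\sum_{M\in\mathcal U_j}\chi_M .$$
Then $|\mathcal U_j|\le2\ell^{5/3}$ and $\|S_j\|_2\le\ell^{-1/6}$.

\emph{One profile.} Fix an admissible profile, and put $M_0=1$ and $M_j=X^{j\ell-k_j}Y^{k_j}$. The corresponding part of $A$ is $\prod_jP_j$, where $P_j=\sum\pi(\omega)^{1/2}\chi_{M_{j-1}\rho(\omega)}$ over words $\omega$ of length $\ell$ with $k_j-k_{j-1}$ ones. All coefficients of $P_j$ are equal. The frequencies of $P_j$ and $S_j$ lie in the group of multiples of $XM_{j-1}$ of degree at most $j\ell$. Nonzero elements of this group have degree in $((j-1)\ell,j\ell]$, so the sum of these groups over $j$ is direct. Hence the pairs $(P_j,S_j)$ are independent. We show that
\begin{equation}\label{eq:gain}
\|(1-S_j)P_j\|_2^2\le(1-c^2)\|P_j\|_2^2 .
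\end{equation}

Replacing an occurrence of $01$ by $10$ adds to the frequency the monomial of the vertex at which this occurrence ends. On average, a word $\omega$ has $(p(1-p)/3+o(1))\ell$ occurrences for which this monomial lies in $\mathcal U_j$. All terms being nonnegative, $\langle S_jP_j,P_j\rangle\ge c^2\|P_j\|_2^2$.

To bound $\|S_jP_j\|_2$, fix $\omega$ and count the solutions $(\omega',M,M')$ of
$$M_{j-1}\bigl(\rho(\omega')-\rho(\omega)\bigr)=M-M',\qquad M,M'\in\mathcal U_j .$$
Evaluation at $1/2$ shows that the degrees of $M$ and $M'$ determine $\omega'$, and hence $M-M'$. Equal degrees force $M=M'$. For distinct degrees, suppose that $(\tilde M,\tilde M')$ is another solution with the same degrees. The equation $M-\tilde M=M'-\tilde M'$ has the form
$$X^aY^b(X^h-Y^h)=\pm X^{a'}Y^{b'}(X^{h'}-Y^{h'}),\qquad h,h'\ge1.$$
The orders of vanishing at $0$ and $1$ give $a=a'$ and $b=b'$, so $h\ne h'$. The derivatives at $1/2$ give $h2^{-h}=h'2^{-h'}$, so $h\le2$. Thus each pair of distinct degrees yields at most five solutions. The total is at most $|\mathcal U_j|+5(\ell/3)^2\le\ell^2$. So $\|S_jP_j\|_2^2\le c^2\|P_j\|_2^2$, and \eqref{eq:gain} follows.

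\emph{Different profiles.} Let $\mathcal J\subset\{1,\dots,m\}$ and $\Psi=\prod_{j\in\mathcal J}(1-S_j)$. For a frequency $t$ of $|\Psi|^2$, let $\Gamma_t$ be the set of words $\gamma$ such that $\rho(\gamma')-\rho(\gamma)=t$ for some $\gamma'$ with a different profile.

Suppose that the profiles differ at $j$. Write $\gamma=\alpha\omega\beta$, where $\omega$ is the last third of the $j$th window. The windows up to $j$ contribute to $t(1/2)$ an integer multiple of $2^{-|\alpha|}$. The later ones contribute less than $2^{-j\ell-\ell/3}$ in absolute value. Assume that $\beta$ is empty or that its first $\ell/3$ letters are not all equal. Then no binary carry reaches $\omega$, so $\gamma'=\alpha'\omega\beta'$ with $\alpha',\beta'$ determined by $\alpha,\beta$. Moreover $M(\alpha')\ne M(\alpha)$, and
$$t=\rho(\alpha')-\rho(\alpha)+\bigl(M(\alpha')-M(\alpha)\bigr)\rho(\omega)+M(\omega)\bigl(M(\alpha')\rho(\beta')-M(\alpha)\rho(\beta)\bigr).$$
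So $\omega$ is determined by $\alpha$, $\beta$, and its number of ones. It follows that
$$\pi(\Gamma_t)\le m(\ell+3)\max(p,1-p)^{\ell/3}.$$

The coefficients of $|\Psi|^2$ have total absolute value at most $\ell^{2m}$, and for fixed $t$ the map $\gamma\mapsto\gamma'$ is injective. Hence the cross terms between different profiles contribute at most $\ell^{2m}\max_t\pi(\Gamma_t)^{1/2}\le e^{-m^2}$ to $\|\Psi A\|_2^2$. Together with \eqref{eq:gain} and independence, this gives $\|\Psi A\|_2^2\le2(1-c^2)^{|\mathcal J|}$.

Finally, expand $1=\prod_j(S_j+(1-S_j))$ and apply the Cauchy--Schwarz inequality to each term:
$$\|A\|_1\le\sum_{\mathcal J}\Bigl\|\prod_{j\notin\mathcal J}S_j\Bigr\|_2\Bigl\|A\prod_{j\in\mathcal J}(1-S_j)\Bigr\|_2\le2\bigl(\ell^{-1/6}+\sqrt{1-c^2}\bigr)^m .$$
This is exponentially small in $m$.
\end{proof}

\subsection{The singularity theorem}

\begin{proposition}\label{prop:towers}
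Along a sequence $n\to\infty$ there are sets $V_n$ of vertices of level $n$ such that $\sum_{v\in V_n}\mu(v)\to1$ and $\pi(v)^{1/2}\|F_v\|_1\le n^{-2}$ for all $v\in V_n$.
\end{proposition}

\begin{proof}
Fix a large $L$ from Proposition~\ref{prop:L1}. Choose trigonometric polynomials $Q_k\ge|A_k|$, with frequencies in the group $\Lambda$ of multiples of $X$ of degree at most $L$, such that $\sum_k(\int Q_k)^{1/2}\le e^{-2}$. Put $J=\lceil\log n\rceil$.

The number of integers up to $x$ with no prime factor greater than $\log^3x$ is $x^{2/3+o(1)}$; see~\cite{HT}. So there are arbitrarily large $n$ for which each of $n,n-1,\dots,n-JL$ has a prime factor greater than $\log^3n$. Select one such prime for each. Let $V_n$ consist of the vertices $(a,b)$ of level $n$ with $a,b>2JL$ such that no selected prime divides an integer of $[a-JL,a]\cup[b-JL,b]$. By unimodality, the binomial distribution gives a residue class modulo $q$ probability at most $1/q+O(n^{-1/2})$. So the towers outside $V_n$ have measure $O(1/\log n)$.

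Let $v\in V_n$, and take any downward path of $JL$ vertices starting at $v-(1,0)$. {\it The values of $C$ on it satisfy no nontrivial integer relation with coefficients less than $\log^3n$ in absolute value.} Indeed, let $w$ be the lowest vertex that occurs in a relation. For each higher $w'$, the selected prime factor of $|w|+1$ divides the numerator of $C(w')/C(w)$ but not its denominator. So it divides the coefficient of $C(w)$.

For a vertex $w$, let $A_k^w(\theta)$ and $Q_k^w(\theta)$ be obtained by the substitution $\chi_P\mapsto e(\theta\,PC(w))$. This is evaluation at a point of the dual of $\Lambda$, so $|A_k^w|\le Q_k^w$. By \eqref{eq:rec},
$$\pi(v)^{1/2}F_v=\sum_{k_1,\dots,k_J}\Pi\cdot\pi(w_J)^{1/2}F_{w_J},\qquad\Pi=\prod_{j=1}^JA_{k_j}^{w_{j-1}},$$
where $w_0=v$ and $w_j=w_{j-1}-(L-k_j,k_j)$. Consider one term, and put $F=\pi(w_J)^{1/2}F_{w_J}$. Both $F$ and $\Pi F$ have $L^2$ norm at most $1$, the latter because its coefficients are among those of $\pi(v)^{1/2}F_v$. By H\"older's inequality,
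$$\|\Pi F\|_1\le\|\Pi\|_1^{1/2}\|\Pi F\|_2^{1/2}\|F\|_2^{1/2}\le\Bigl(\int_0^1\prod_jQ_{k_j}^{w_{j-1}}\,d\theta\Bigr)^{1/2}.$$

Choose a path through $w_0,\dots,w_J$. For any word $\gamma$ of length $L$, the polynomials $XM(\gamma_1\dots\gamma_i)$, $0\le i<L$, form a $\Z$-basis of $\Lambda$. So the frequencies of the $j$th factor are integer combinations of the values of $C$ on the $j$th piece of the path, shifted by $-(1,0)$. The coefficients are bounded independently of $n$. Since there are no relations, the last integral equals $\prod_j\int Q_{k_j}$. Summing over $k_1,\dots,k_J$ gives the bound $e^{-2J}\le n^{-2}$.
\end{proof}

\begin{theorem}[singularity of the spectrum]\label{th:sing}
For every $p\in(0,1)$, the maximal spectral type of $(T,\mu_p)$ is singular with respect to Lebesgue measure.
\end{theorem}

\begin{proof}
Let $Ug=g\circ T^{-1}$. If the theorem fails, there is $g\ne0$ whose spectral measure has a density bounded by $1$. We show that $g$ is orthogonal to every cylinder function $f$, which is a contradiction.

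Fix $\eps\in(0,1/4)$. For $v\in V_n$, put $h=\lceil\eps C(v)\rceil$ and
$$W_1(z)=\sum_{r=0}^{C(v)-h}z^r,\qquad W_2(z)=\frac1h\sum_{r=0}^{h-1}z^r,\qquad W_1(z)W_2(z)=\sum_{r=0}^{C(v)-1}b_v(r)z^r .$$
Then $0\le b_v\le1$, and $b_v(r)=1$ for all but at most $2\eps C(v)$ values of $r$. Let $\tilde f_v=\sum_rb_v(r)f_v(r)U^r1_{B_v}$. Writing $U_\theta=e(-\theta)U$, we have
$$\langle\tilde f_v,g\rangle=\int_0^1F_v(\theta)\,\bigl\langle W_1(U_\theta)1_{B_v},\,W_2(U_\theta)^*g\bigr\rangle\,d\theta .$$
The first vector has norm at most $\mu(v)^{1/2}$, because the floors are disjoint. The second has norm at most $h^{-1/2}$, by the bound on the density. Hence
$$|\langle\tilde f_v,g\rangle|\le\eps^{-1/2}\pi(v)^{1/2}\|F_v\|_1\le\eps^{-1/2}n^{-2},$$
and the sum over $v\in V_n$ tends to zero. On the other hand, $\|f-\sum_{V_n}\tilde f_v\|_2^2\le2\eps+o(1)$. Since $\eps$ is arbitrary, $\langle f,g\rangle=0$.
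\end{proof}

Host~\cite{Ho} proved that a mixing automorphism with singular spectrum is mixing of all orders. Also, every word of the subshift studied in~\cite{MP} occurs in the coding of some tower, so the image of $\mu_{1/2}$ has full support on that subshift. Our two theorems therefore give the following.

\begin{corollary}
The automorphism $(T,\mu_{1/2})$ is mixing of all orders, and its spectrum on the orthogonal complement of the constants is singular continuous. The Pascal subshift is topologically mixing.
\end{corollary}

It remains to decide whether $(T,\mu_p)$ is mixing for $p\ne1/2$. The symmetry of the measure is used most substantially in Sections~3.3 and~4. There the heights of neighboring towers agree up to a relative error of order $n^{-1/2}$, which is what allows the simultaneous exchanges to preserve the overlaps of blocks.

\begin{thebibliography}{99}
\bibitem{Ad} T.~M.~Adams, Smorodinsky's conjecture on rank-one mixing, \emph{Proc. Amer. Math. Soc.} \textbf{126} (1998), 739--744.
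\bibitem{AP} T.~M.~Adams and K.~Petersen, Binomial-coefficient multiples of irrationals, \emph{Monatsh. Math.} \textbf{125} (1998), 269--278.
\bibitem{Bo} J.~Bourgain, On the spectral type of Ornstein's class one transformations, \emph{Israel J. Math.} \textbf{84} (1993), 53--63.
\bibitem{BS} A.~I.~Bufetov and B.~Solomyak, On the modulus of continuity for spectral measures in substitution dynamics, arXiv:1305.7373.
\bibitem{CV} F.~Comets and V.~Vargas, Majorizing multiplicative cascades for directed polymers in random media, \emph{ALEA} \textbf{2} (2006), 267--277.
\bibitem{FPS} S.~Frick, K.~Petersen, and S.~Shields, Dynamical properties of some adic systems with arbitrary orderings, arXiv:1506.07303.
\bibitem{HIK} A.~Hajian, Y.~Ito, and S.~Kakutani, Invariant measures and orbits of dissipative transformations, \emph{Adv. Math.} \textbf{9} (1972), 52--65.
\bibitem{HT} A.~Hildebrand and G.~Tenenbaum, Integers without large prime factors, \emph{J. Th\'eor. Nombres Bordeaux} \textbf{5} (1993), 411--484.
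\bibitem{Ho} B.~Host, Mixing of all orders and pairwise independent joinings of systems with singular spectrum, \emph{Israel J. Math.} \textbf{76} (1991), 289--298.
\bibitem{JR} \'E.~Janvresse and T.~de~la~Rue, The Pascal adic transformation is loosely Bernoulli, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} \textbf{40} (2004), 133--139.
\bibitem{JRV} \'E.~Janvresse, T.~de~la~Rue, and Y.~Velenik, Self-similar corrections to the ergodic theorem for the Pascal-adic transformation, \emph{Stoch. Dyn.} \textbf{5} (2005), 1--25.
\bibitem{La} H.~Lacoin, New bounds for the free energy of directed polymers in dimension $1+1$ and $1+2$, \emph{Comm. Math. Phys.} \textbf{294} (2010), 471--503.
\bibitem{LSV} D.~Lind, K.~Schmidt, and E.~Verbitskiy, Entropy and growth rate of periodic points of algebraic $\Z^d$-actions, arXiv:0912.5169.
\bibitem{MP} X.~M\'ela and K.~Petersen, Dynamical properties of the Pascal adic transformation, \emph{Ergodic Theory Dynam. Systems} \textbf{25} (2005), 227--256.
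\bibitem{MV} H.~L.~Montgomery and R.~C.~Vaughan, The large sieve, \emph{Mathematika} \textbf{20} (1973), 119--134.
\bibitem{PS} K.~Petersen and K.~Schmidt, Symmetric Gibbs measures, \emph{Trans. Amer. Math. Soc.} \textbf{349} (1997), 2775--2811.
\bibitem{V82} A.~M.~Vershik, A theorem on periodic Markov approximation in ergodic theory, \emph{Zap. Nauchn. Sem. LOMI} \textbf{115} (1982), 72--82.
\bibitem{V11} A.~M.~Vershik, The Pascal automorphism has a continuous spectrum, \emph{Funktsional. Anal. i Prilozhen.} \textbf{45} (2011), no.~3, 16--33.
\bibitem{V15} A.~M.~Vershik, Several remarks on Pascal automorphism and infinite ergodic theory, arXiv:1512.03721.
\bibitem{VZ} A.~M.~Vershik and P.~B.~Zatitskiy, Combinatorial invariants of metric filtrations and automorphisms; the universal adic graph, arXiv:1812.07841.
\end{thebibliography}
\end{document}
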